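\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{mainthm}{\textsc{Theorem}}
\newtheorem{maincor}{\textsc{Corollary}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\eps}{\varepsilon}

\title{Arbitrarily long gaps in the minimal periods\\ of superquadratic Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1978 Rabinowitz proved that a superquadratic Hamiltonian system has a non-constant $T$-periodic solution for every $T>0$, and conjectured that $T$ can be taken to be the minimal period. Ekeland and Hofer confirmed this for strictly convex Hamiltonians. Bott-type iteration formulas later produced solutions of minimal period at least $T/C$, with $C$ depending only on the dimension, for convex Hamiltonians and for second order systems. Whether a bound of this kind holds for general first order systems was left open.

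We prove that there is no such bound. For every $n\ge3$ and every compact interval $[a,b]\subset(0,\infty)$, however large $b/a$ is, we construct a smooth Hamiltonian on $\R^{2n}$ which satisfies Rabinowitz's hypotheses and has no periodic orbit of minimal period in $[a,b]$. In particular, all non-constant $T$-periodic solutions can be iterates of arbitrarily high order.
\vskip0.2truecm
\noindent\textbf{AMS Subject Classification:} 37J46, 34C25, 53D20.
\vskip0.1truecm
\noindent\textbf{Keywords:} minimal period, Rabinowitz conjecture, Bott iteration formula, Hamiltonian circle action, relative equilibrium.
\end{abstract}

\tableofcontents

\section{Introduction and description of the main results}

Variational methods produce solutions with a prescribed period, but they do not say whether the solution found is prime or is a shorter orbit traversed several times. The usual way to decide is to compare the index of an orbit with the indices of its iterates. This theory began with Bott's formula for closed geodesics \cite{Bot56}. Ekeland \cite{Eke90} extended it to convex Hamiltonian systems and Long \cite{Lon02} to arbitrary symplectic paths. Hu, Portaluri and Yang \cite{HPY17} gave a version for orbits with dihedral symmetry.

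One of the problems that drove this development is due to Rabinowitz \cite{Rab78}. Consider the system
\begin{equation}\label{eq:HS}
\dot z=J\nabla H(z),\qquad z\in\R^{2n},
\end{equation}
under the following hypotheses.
\begin{itemize}
\item[(H1)] $H\in C^1(\R^{2n})$ and $H\ge0$.
\item[(H2)] $H(z)=o(|z|^2)$ as $z\to0$.
\item[(H3)] For some $\mu>2$ and all large $|z|$, one has $0<\mu H(z)\le\langle\nabla H(z),z\rangle$.
\end{itemize}
Rabinowitz proved that \eqref{eq:HS} has a non-constant $T$-periodic solution for every $T>0$. He conjectured that it has one of minimal period $T$.

In 1985 Ekeland and Hofer \cite{EH85} proved the conjecture for strictly convex $H$. Dong and Long \cite{DL97} used the iteration theory of the Maslov-type index to weaken the convexity assumption. Under weaker assumptions still, the same method bounds the order of iteration. Fei, Kim and Wang \cite{FKW99} found a $T$-periodic solution of minimal period at least $T/(2n)$ when $H''\ge0$. Bounds for brake orbits were obtained by Liu \cite{Liu10} and Zhang \cite{Zha15}, and partially convex reversible systems are studied in \cite{Zho25}, where the conjecture is recorded as open. For second order systems $\ddot x+\nabla V(x)=0$, Long \cite{Lon94} obtained minimal period at least $T/(n+2)$ with no convexity at all.

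These results suggest a weak form of the conjecture: \emph{under} (H1)--(H3) \emph{there is a non-constant $T$-periodic solution of minimal period at least $T/C(n)$}. Liu \cite[\S1]{Liu10} points out that this first order analogue of Long's theorem is unknown. We show that it fails, for every constant, in every dimension $2n\ge6$.

Several ingredients of the proof have a history. That a family of periodic orbits can end on a multiple cover of a shorter orbit is the basic phenomenon in the continuation theory of Alligood, Mallet-Paret and Yorke \cite{AMY81,MY82}. The reduction near a manifold of closed orbits is the averaging of Weinstein and Moser \cite{Wei73,Mos76}. The flexibility of loops used in the appendix is a simple case of the $h$-principle for isotropic embeddings \cite{Gro86,Lau86}. Altering a Hamiltonian in thin neighbourhoods of isotropic sets is familiar from \cite{Gin95,BHS18}.

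\subsection{Set-up, description of the problem and main results}

\begin{mainthm}[Gaps of arbitrary length]\label{thm:main}
Let $n\ge3$ and $0<a<b$. There is $H\in C^\infty(\R^{2n})$ with the following properties.
\begin{itemize}
\item[(i)] $H>0$ away from the origin. Near the origin $H$ is a multiple of $|z|^4$, and outside a compact set it is the square of a positive definite quadratic form. In particular $H$ satisfies {\rm(H1)--(H3)}.
\item[(ii)] No non-constant periodic solution of \eqref{eq:HS} has minimal period in $[a,b]$.
\end{itemize}
Moreover, $H$ can be chosen arbitrarily close, uniformly on $\R^{2n}$, to a convex function which depends only on $n$, $a$ and $b$.
\end{mainthm}

Any instance of Theorem \ref{thm:main} contradicts Rabinowitz's conjecture. Its substance, however, is that $b/a$ is arbitrary while the dimension stays fixed. This is what rules out the weak form.

\begin{maincor}[No bound on the order of iteration]\label{cor:order}
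Let $n\ge3$, $T>0$, and let $\ell\ge2$ be an integer. There is $H$ as in Theorem \ref{thm:main}(i) such that, for every $T'\in[T,\ell T]$, every non-constant $T'$-periodic solution has minimal period less than $T/\ell$.
\end{maincor}

The iteration method bounds the order of an iterate by bounding the mean index of the prime orbit from below. The next statement shows that (H1)--(H3) provide no such lower bound. We write $i_1(z;T)$ for the Maslov-type index of $z$ on $[0,T]$, and $\hat\imath(z)$ for its mean index per minimal period.

\begin{maincor}\label{cor:index}
Let $n\ge3$ and $T,\delta>0$. There is $H$ as in Theorem \ref{thm:main}(i) such that every non-constant $T$-periodic solution satisfies $|\hat\imath(z)|\le\delta\,(|i_1(z;T)|+n)$.
\end{maincor}

\begin{rem}
Nothing is claimed for $n=2$. Our Hamiltonians have degenerate orbits and open sets of equilibria, which (H1)--(H3) allow. We do not treat Hamiltonians that are analytic, or whose energy levels are all star-shaped.
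\end{rem}

\paragraph{The idea of the proof.}
The flow is slow near the origin and fast at infinity, so families of orbits tend to cross the interval $[a,b]$. Near an orbit of a circle action with isotropy $\Z_k$, the orbit space has a coordinate $\zeta=w^k$. In this coordinate the exceptional orbits form a submanifold of codimension two. A critical point of the reduced Hamiltonian that lies in this submanifold represents an orbit $k$ times shorter than its neighbours. We attach such a submanifold to each crossing family through a region where $H$ is constant, and push the family into it (Sections \ref{sec:prelim} and \ref{sec:transport}).

For a long interval, resonances of high order produce further crossings, and all of them must be controlled. We use a family of ellipsoids on which $n-1$ coordinates rotate fast while the last one rotates slowly and is stretched by the factor $k$. Crossings then occur on finitely many levels only (Section \ref{sec:ellipsoids}). They are removed in Section \ref{sec:removal}, where the last coordinate is finally accelerated using the $\Z_k$ isotropy of the outermost ellipsoid.

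\paragraph{Notation.}
We identify $\R^{2n}$ with $\C^n$ and $J$ with $i$. Multiplying $H$ by a constant rescales time, so we may assume that
\[
[a,b]=[2\pi/\kappa,\,2\pi],\qquad \kappa>1 .
\]
The \emph{frequency} of a non-constant periodic orbit is $2\pi$ divided by its minimal period. The orbit is \emph{forbidden} if its frequency lies in $[1,\kappa]$.

We fix two smooth functions on $\R$. The cut-off $\chi:\R\to[0,1]$ is even, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. The ramp $f$ satisfies $f(r)=0$ for $r\le-1$, $f(r)=r$ for $r\ge1$, and $f''>0$ on $(-1,1)$.

\section{Equivariant preliminaries}\label{sec:prelim}

\subsection{Relative equilibria of slow perturbations}

We use Yorke's bound \cite{Yor69}: if a $C^1$ vector field $\xi$ on an open set of $\R^d$ satisfies $\|D\xi\|<2\pi/\tau$ along a $\tau$-periodic orbit $z$, then $z$ is constant. This is Wirtinger's inequality applied to $\dot z$.

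Let $s$ be the \emph{moment map} of a locally free circle action on an open set $\mathcal N\subset\C^n$, so that the flow of $X_s=J\nabla s$ is $2\pi$-periodic. A \emph{relative equilibrium} of an invariant Hamiltonian $H$ is a circle orbit along which $dH=v\,ds$. We call $v$ its \emph{velocity}. If the isotropy group is $\Z_d$, the frequency is $d|v|$.

\begin{lem}\label{lem:slow}
Let $h(S,z)$ be smooth on $\R\times\mathcal N$ and invariant in $z$, and put $H_\eps(z)=\eps\,h(s(z)/\eps,z)$. Let $\mathcal K\subset\R\times\mathcal N$ be compact. For small $\eps>0$, every periodic orbit of $H_\eps$ of period at most $2\pi$ through a point $z$ with $(s(z)/\eps,z)\in\mathcal K$ is a relative equilibrium. Its velocity is $h_S+O(\eps)$.
\end{lem}

\begin{proof}
The function $s$ is conserved, and on the level $s=\eps S$ we have $X_{H_\eps}=h_SX_s+\eps X_{h(S,\cdot)}$. A circle orbit with isotropy $\Z_d$ has a neighbourhood $(S^1\times D)/\Z_d$, where $D$ is a disc. The field $X_s$ projects to zero on $D$. So, for fixed $S$, the motion in $D$ is governed by a field which is $O(\eps)$ in $C^1$.

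An orbit starting in a smaller disc therefore stays in $D$ for time $2\pi d$. If it is $\tau$-periodic, its projection is $d\tau$-periodic, hence constant by Yorke's bound. Finitely many smaller discs suffice, by compactness.
\end{proof}

\subsection{Cores and arms}

Let $j$ and $k$ be coprime integers, $k\ge2$. On $S^1\times\R\times\C\times\C^{n-2}$ take coordinates $(\vartheta,\varsigma,w,u)$ and the product symplectic form, with $d\varsigma\wedge d\vartheta$ on the first two factors. The function $s=k\varsigma+j|w|^2/2$ generates the action
\[
(\vartheta,\varsigma,w,u)\longmapsto(\vartheta+k\theta,\varsigma,e^{ij\theta}w,u).
\]
We call this model a \emph{core of order $k$}. The action is free where $w\ne0$ and has isotropy $\Z_k$ where $w=0$. The invariant functions
\[
s,\qquad \zeta=w^ke^{-ij\vartheta},\qquad u
\]
separate orbits, and they define a submersion where $w\neq0$. A \emph{pinwheel} is a set $\Pi=\{s=0,\ u=0,\ \zeta\in[0,\zeta_0]\}$. It is a half-open annulus of free orbits together with one exceptional orbit.

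\begin{lem}\label{lem:arm}
Let $n\ge3$, and let $O\subset\C^n$ be open, connected and simply connected. Let $s=\sum_l m_l|z_l|^2/2-c$ with integer weights $m_l$, and let $k$ be a prime not dividing $\sum_l m_l$. Let $C\subset\{s=0\}$ be a compact annulus of free orbits with a boundary orbit $\gamma\subset O$. Let $E$ be a finite union of submanifolds of dimension at most two, compact and disjoint from $\gamma$.

Then a neighbourhood of a pinwheel $\Pi$ in a core of order $k$ embeds symplectically in $O$ in such a way that:
\begin{itemize}
\item[(i)] the orbit $\{\zeta=\zeta_0\}$ of $\Pi$ is $\gamma$, the two moment maps agree near $\gamma$, and $\Pi$ continues $C$ smoothly across $\gamma$;
\item[(ii)] $\Pi\cap C=\gamma$ and $\Pi\cap E=\emptyset$.
\end{itemize}
\end{lem}

The proof is in Appendix \ref{app}. We call $C\cup\Pi$ an \emph{arm}. On a thin neighbourhood of an arm the two moment maps fit together into one, still denoted by $s$.

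If we use $(s,\zeta,u)$ as coordinates near the exceptional orbit, the orbit space of this neighbourhood is a smooth manifold on which $s$ is a submersion. By patching vector fields transverse to the levels of $s$, we write it as a product with coordinates $(s,x)$, where $x$ ranges over a $(2n-2)$-manifold $X$. We can take $x=(\zeta,u)$ near the exceptional orbit, and we can keep any given product structure near the other end of $C$. Put $Z=\{\zeta=0\}\subset X$.

Every $h\in C^\infty(\R\times X)$ defines a smooth invariant Hamiltonian $\eps h(s/\eps,x)$. Over $X\setminus Z$ its relative equilibria are the points where $d_xh=0$. Over $Z$ they satisfy $d_x(h|_Z)=0$. In both cases the velocity is $h_S$. So every forbidden relative equilibrium comes from a forbidden point in the following sense.

\begin{defn}
A point $(S,x)$ is \emph{forbidden for $h$} if either
\begin{itemize}
\item $x\notin Z$, $d_xh=0$ and $1\le|h_S|\le\kappa$; or
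\item $x\in Z$, $d_x(h|_Z)=0$ and $1\le k|h_S|\le\kappa$.
\end{itemize}
\end{defn}

\section{Transporting forbidden orbits into a core}\label{sec:transport}

This section is finite dimensional, and its coordinates need not be symplectic.

\begin{defn}
A \emph{gate} of $h\in C^\infty(\R\times X)$ is an arc $\{S=S_0,\ y=0,\ 0\le t\le L\}$, where $(t,y)$ are local coordinates on $X\setminus Z$, near which
\[
h=G(U,t),\qquad U=S-S_0-Q(y).
\]
Here $Q$ is a non-degenerate quadratic form, $G(0,t)=0$, and $G$ vanishes near $(0,L)$. The function $v(t)=G_U(0,t)$ is required to satisfy
\[
v\ge0,\qquad v(0)>\kappa+1,\qquad v'(t)<0\ \text{ whenever }\ 3/4\le v(t)\le\kappa+1 .
\]
The gate \emph{leads to a core} if its projection to $X$ extends to an embedded arc with the following properties. The arc meets $Z$ only at its endpoint $\zeta=u=0$, which it reaches along the positive real $\zeta$-axis. The function $h$ vanishes near $\{S_0\}\times(\text{added arc})$, and it vanishes for all $S$ over a neighbourhood of the endpoint.
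\end{defn}

A gate is thus a family of relative equilibria whose velocity falls from above $\kappa$ to zero.

\begin{prop}\label{prop:transport}
Suppose that a gate of $h$ leads to a core of order $k>4\kappa$. Then there is $\tilde h\in C^\infty(\R\times X)$ such that every forbidden point of $\tilde h$ is a forbidden point of $h$ not lying on the gate. The difference $\tilde h-h$ has compact support, over an arbitrarily small neighbourhood of the extended arc.
\end{prop}

\begin{proof}
We may take $S_0=0$. Fix $0<\eta<\min\{1/k,\,1/(8\kappa+8)\}$. Choose an odd, compactly supported function $\psi$ with $\psi(r)=r$ near $0$ and $\psi'\ge-\eta$, which is concave on an interval $[0,r_1]$ and non-increasing on $[r_1,\infty)$. Then $\psi'\le1$, and for $r>0$
\begin{equation}\label{eq:psi}
\psi(r)-r\psi'(r)\ge0,\quad\text{with strict inequality if } 0<\psi'(r)<1 .
\end{equation}

\emph{Step 1: a platform around the core.}
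We construct a compactly supported function $P_*(S,u)$, equal to $S/2$ near the origin, such that
\begin{equation}\label{eq:platform}
-\eta\le\partial_SP_*\le\tfrac34,\qquad
\partial_{u_1}P_*\ne0\ \text{ wherever }\ \tfrac1k\le\partial_SP_*\le\tfrac14 .
\end{equation}
Here $u_1$ is a real coordinate of $u\in\C^{n-2}$. Start from
\[
P^1=\tfrac12\psi(S+cu_1)\,\chi(|u|/\delta),
\]
with $\delta$ small. We have $\partial_{u_1}P^1=c\,\partial_SP^1+O(1)$ uniformly in $c$, so $P^1$ satisfies \eqref{eq:platform} for large $c$. Near the origin $P^1=(S+cu_1)/2$. Put
\[
P_*=P^1-\tfrac c2\,u_1\,\chi(S/\rho)\,\chi(|u|/\rho^2).
\]
For small $\rho$ the correction is supported where $P^1$ is linear, and there $\partial_SP_*=1/2+O(\rho)$. So \eqref{eq:platform} still holds.

Write $\zeta=\zeta_1+i\zeta_2$ and put $P=\chi(\zeta_1/\delta)\chi(\zeta_2/\delta)P_*$. For small $\delta$, the function $h$ vanishes near the support of $P$. Over a small open ball $D$ about the core point, $P=S/2$ for small $|S|$.

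\emph{Step 2: bending the arc into $Z$.}
Alter the extended arc inside $D$ so that it ends with a segment contained in $Z$. Extend the coordinates $(t,y)$ along it, so that the arc is $\{y=0,\ 0\le t\le t_3\}$ and the final segment is $t_2\le t\le t_3$. Take $t$ to be a function of $\zeta_1$ where $\chi(\zeta_1/\delta)$ varies. Near the arc, at height $S=0$, we then have $P=\mu(t)S$ with $0\le\mu\le1/2$. Extending $G$ by zero,
\[
h+P=G_1(U,t)+\mu(t)Q(y),\qquad G_1=G+\mu(t)U .
\]
Let $v_1=\partial_UG_1(0,\cdot)=v+\mu$. Since $\mu=0$ where $v\neq0$, we still have $v_1'<0$ wherever $3/4\le v_1\le\kappa+1$.

\emph{Step 3: a fast channel along the arc.}
Choose $t_1>0$ such that $v>\kappa+1$ on $[0,t_1]$. Let $\nu:\R\to[0,\kappa+1]$ be supported in $(0,t_3)$ and equal to $\kappa+1$ on $[t_1,t_2]$. Define
\[
\tilde h=h+P+\nu(t)\,\lambda(t)\,\psi\!\left(\frac{U}{\lambda(t)}\right)\chi\!\left(\frac{|y|}{\delta'}\right),
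\qquad \lambda(t)=\lambda_0e^{-\Lambda t}.
\]
We choose first $\delta'$ small, then $\Lambda$ large, then $\lambda_0$ small. Put $r=U/\lambda$. The last term is supported in the box
\[
\mathcal B=\{0\le t\le t_3,\ \ |y|\le2\delta',\ \ |r|\le r_2\},
\]
where $[-r_2,r_2]$ contains the support of $\psi$. The formulas of Step 2 hold on $\mathcal B$, and $\mathcal B$ meets $Z$ only over $D$. The box contains the gate.

\emph{Step 4: there is no forbidden point in $\mathcal B$ or in the support of $P$.}
On $\operatorname{supp}P\setminus\mathcal B$ we have $\tilde h=P$, so $|\tilde h_S|<1$ and no point off $Z$ is forbidden. A forbidden point on $Z$ would have $1/k\le\tilde h_S\le\kappa/k<1/4$, because $\tilde h_S\ge-\eta>-1/k$. This is excluded by \eqref{eq:platform}.

On $\mathcal B$ we have
\begin{equation}\label{eq:hS}
\tilde h_S=v_1(t)+\nu\,\psi'(r)\,\chi+O(\lambda_0),\qquad \nu\psi'\chi\ge-\tfrac18 .
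\end{equation}
Over $D$ this gives $\tilde h_S>1/4>\kappa/k$. So no point of $\mathcal B$ on $Z$ is forbidden.

Suppose that a point of $\mathcal B$ off $Z$ is forbidden. By \eqref{eq:hS}, $\tilde h_S\in[1,\kappa]$ and $t>t_1$. Next,
\[
0=\partial_y\tilde h=-(\tilde h_S-\mu)\nabla Q(y)+\nu\lambda\psi(r)\,\nabla_y\big[\chi(|y|/\delta')\big].
\]
We have $\tilde h_S-\mu\ge1/2$. The last term is $O(\lambda_0)$ and vanishes for $|y|\le\delta'$. Hence $y=0$. The final segment lies in $Z$, so $t_1<t<t_2$ and $\nu=\kappa+1$. Therefore
\begin{equation}\label{eq:ht}
0=\frac{\tilde h_t}{\lambda}=r\big(v_1'(t)+O(\lambda_0)\big)-\Lambda(\kappa+1)\big(\psi(r)-r\psi'(r)\big).
\end{equation}
We have $r\ne0$, since $r=0$ gives $\tilde h_S\ge\kappa+1$. The two signs of $r$ are treated in the same way, so assume $r>0$.

If $v_1(t)\ge3/4$, then \eqref{eq:hS} gives $v_1(t)\le\kappa+1$. So $v_1'(t)$ is negative and bounded away from zero. By \eqref{eq:psi} the right side of \eqref{eq:ht} is negative, a contradiction.

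If $v_1(t)<3/4$, then \eqref{eq:hS} gives $1/5\le(\kappa+1)\psi'(r)\le\kappa+1/2$. So $\psi'(r)$ lies in a fixed compact subinterval of $(0,1)$, and $\psi-r\psi'$ has a positive lower bound independent of $\Lambda$ and $\lambda_0$. For large $\Lambda$ the right side of \eqref{eq:ht} is again negative.

Outside $\mathcal B\cup\operatorname{supp}P$ we have $\tilde h=h$, and the proof is complete.
\end{proof}

\section{A family of ellipsoids and its resonant levels}\label{sec:ellipsoids}

Write $z=(z',z_n)$, and put $A=|z'|^2/2$ and $B=|z_n|^2/2$. Fix an integer $N>\kappa$ and a prime $k>2nN$, and put
\[
N_1=3\kappa N,\qquad e_*=1-1/k .
\]
Call $e\in[0,e_*]$ \emph{resonant} if $1-e=p/m$ in lowest terms with $m\le N$. There are finitely many resonant values $0=e_0<e_1<\cdots$, all smaller than $e_*$.

Surround them by disjoint intervals which do not contain $e_*$, and in which every other rational number has denominator greater than $N_1$. Choose a smooth function $\beta:[0,e_*]\to[N,N_1]$, equal to $N_1$ near each $e_i$, and equal to $N$ outside these intervals and near $e_*$. Then
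\begin{equation}\label{eq:nonres}
\beta(e)<m\qquad\text{if $1-e=p/m$ in lowest terms and $e$ is not resonant.}
\end{equation}
Put $\alpha(e)=\int_0^e 1/\beta$.

\subsection{The arms}

For each $i$ write $1-e_i=p/m$ in lowest terms, and let $s_i^0=mA+pB-m$. This function generates the action $(e^{im\theta}z',e^{ip\theta}z_n)$, whose weights have sum less than $k$. Where $z'\ne0$, the orbit space has coordinates $(s_i^0,x)$ with
\[
x=[z'/|z'|,\,z_n]\in X_i=(S^{2n-3}\times\C)/S^1 .
\]
The part $B>0$ of $X_i$ consists of free orbits. It is a product $(0,\infty)\times Y_i$ with coordinates $(B,y)$, where $Y_i=(S^{2n-3}\times S^1)/S^1$ is a closed manifold.

For $i\ge1$, fix a Morse function $q_i$ on $Y_i$ and \emph{mark} its critical points. For $i=0$ the action is free, and $X_0$ is a complex line bundle over $\CP^{n-2}$. Fix a Morse function $q_0\ge0$ on $\CP^{n-2}$, and mark one point of $Y_0$ over each of its critical points. To each marked point $y_0\in Y_i$ we associate the annulus
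\[
C=\{s_i^0=0,\ \ y=y_0,\ \ 1/8\le B\le1/2\}.
\]
These annuli are pairwise disjoint. Their ends $B=1/2$ lie in the open set
\[
O=\{A+B<1\}\cup\{B>1/4,\ A+B/k<1\}.
\]
Shrinking $z'$ retracts $O$ onto a disc, so $O$ is contractible.

We apply Lemma \ref{lem:arm} to the annuli one after another. We obtain disjoint arms $\Gamma=C\cup\Pi$, whose pinwheels lie in $O\setminus\{0\}$ and whose cores have order $k$. We write $e_\Gamma=e_i$ if $\Gamma$ is attached to level $i$.

From now on, $X_i$ denotes the part $B<1/4$ of the space above, together with thin neighbourhoods of the arcs which represent the arms of level $i$. None of these choices depends on the small parameters introduced below.

\subsection{The unperturbed Hamiltonian}

Let $\sigma>0$ be small. The ellipsoids
\begin{equation}\label{eq:ell}
A+(1-e)B=1+\sigma\alpha(e),\qquad 0\le e\le e_*,
\end{equation}
foliate a shell around the ball $\{A+B\le1\}$. Let $\Omega$ be the union of the ball and the shell. Define $H_0=\sigma$ on the ball, and $H_0=\sigma(1+e)$ on the ellipsoid \eqref{eq:ell}. On the shell, $z'$ and $z_n$ rotate with angular velocities
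\begin{equation}\label{eq:freq}
(\partial_AH_0,\partial_BH_0)=\frac{(1,\,1-e)}{1/\beta(e)+B/\sigma}.
\end{equation}
The function $\alpha$ is affine near each $e_i$, so \eqref{eq:ell} can be solved there explicitly. With $s_i=s_i^0-\sigma m\alpha(e_i)$, we find near the level $s_i=0$ that
\[
H_0=\sigma(1+e_i)+\frac{s_i}{m\,(1/N_1+B/\sigma)} .
\]
For $i=0$ one must replace $s_0$ by $\max(s_0,0)$. On $\{B\ge1/16\}$ in the shell, $H_0/\sigma$ is bounded in $C^2$ uniformly in $\sigma$.

We now make the Hamiltonian constant along the arms. Let $\varphi(B)$ be smooth and non-decreasing, with $\varphi=0$ for $B\le1/16$, and with $\varphi=1$ exactly for $B\ge1/8$. Put
\[
\varphi_i=\varphi(B)\,\chi\big((A+(1-e_i)B-1)/\delta\big).
\]
We fix $\delta$, independently of $\sigma$, so small that the $\varphi_i$ have disjoint supports, contained in $\{A+B/k<1\}$. Define
\[
H_1=H_0+\sum_i\varphi_i\cdot\big(\sigma(1+e_i)-H_0\big).
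\]
This is a function of $(A,B)$. It is smooth except on $\{s_0=0,\ B\le1/8\}$. On compact subsets of $O$, the function $H_1/\sigma$ is bounded in $C^2$ uniformly in $\sigma$.

For each arm choose a cut-off $\varphi_\Gamma$ which equals $1$ near its pinwheel and vanishes near the other arms. We take their supports compact, disjoint, and contained in $O\setminus\{0\}$. Let $\varphi_\circ$ be a smooth function which equals $|z|^4$ near the origin, is positive elsewhere, and equals $1$ outside a small ball disjoint from the arms. Define
\[
H_2=\varphi_\circ\cdot\Big(H_1+\sum_\Gamma\varphi_\Gamma\cdot\big(\sigma(1+e_\Gamma)-H_1\big)\Big).
\]
For small $\sigma$, near the level $s_i=0$ over $X_i$, we obtain
\begin{equation}\label{eq:level}
H_2=\sigma(1+e_i)+v_i(B)\,s_i,\qquad v_i(B)=\frac{1-\varphi(B)}{m\,(1/N_1+B/\sigma)} .
\end{equation}
Again $\max(s_0,0)$ replaces $s_0$, and $v_i$ is understood to be zero along the arms. Note that
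\begin{equation}\label{eq:vi}
v_i(0)=N_1/m\ge3\kappa,\qquad v_i'<0\ \text{ wherever }v_i>0 .
\end{equation}

\begin{lem}\label{lem:skeleton}
For small $\sigma$, every forbidden orbit of $H_2$ in the interior of $\Omega$ meets one of the sets $\{s_i=0,\ B\le1/8\}$.
\end{lem}

\begin{proof}
Suppose first that the orbit meets the support of some $\varphi_\Gamma$ or of $1-\varphi_\circ$. There the speed is $O(\sigma)$, so for time $2\pi$ the orbit stays in a fixed compact subset of $O$. On that subset $D^2H_2=O(\sigma)$, and Yorke's bound shows that the orbit is not forbidden.

Any other orbit is an orbit of $H_1$, so $A$ and $B$ are constant along it. If it lies in the open ball or in $\{B\ge1/16\}$, its angular velocities are $O(\sigma)$, and it is not forbidden. Otherwise it is governed by \eqref{eq:freq}, and $z'\ne0$.

If $z_n=0$, the frequency is $\beta(e)\ge N>\kappa$. If $z_n\neq0$, periodicity forces $1-e=p/m$ in lowest terms, and the frequency is at most $\beta(e)/m$. By \eqref{eq:nonres}, this is less than $1$ unless $e$ is resonant.
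\end{proof}

We fix such a $\sigma$ from now on.

\section{Removing the forbidden orbits}\label{sec:removal}

By \eqref{eq:level}, near level $i$ we have $H_2=\sigma(1+e_i)+\eps h(s_i/\eps,x)$ for every $\eps>0$. Here $h=v_i(B)S$ if $i\ge1$, and $h=v_0(B)\max(S,0)$ if $i=0$. We now replace these functions, on compact sets, by smooth functions without forbidden points.

\subsection{The intermediate levels}

Let $i\ge1$. By \eqref{eq:vi} we can choose $B_0>0$ with $v_i(B_0)>2\kappa$. Let $\chi_0:\R\to[0,1]$ vanish near $0$ and equal $1$ for $B\ge B_0$. For large $R$ put
\[
h=v_i(B)\,\big(S-\chi_0(B)\,\chi(S/R)\,q_i(y)\big).
\]
For $B\le B_0$ we have $h_S\ge v_i(B)/2>\kappa$. So every relative equilibrium there has frequency greater than $\kappa$, including those with $z_n=0$.

At a forbidden point with $B>B_0$ we have $v_i>0$, hence $v_i'<0$. The equation $\partial_Bh=0$ gives $S=\chi(S/R)q_i(y)$, and so $S=q_i(y)$ since $R$ is large. The equation $\partial_yh=0$ then gives $dq_i=0$. Thus all forbidden points lie on the arcs
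\[
\{S=q_i(y_0),\ \ y=y_0,\ \ B\ge B_0\},\qquad y_0\text{ marked}.
\]
Take $t=B-B_0$, and take Morse coordinates for $q_i$ at $y_0$. Each of these arcs is then a gate, with $G=v_i(B)U$, and it leads to a core along its arm. Applying Proposition \ref{prop:transport} to each gate, we obtain a function $h_i$ without forbidden points.

\subsection{The first level}

Let $i=0$, and note that $v_0(0)=N_1>\kappa+1$. Put $q=M(B+q_0)$, with $M$ large. Choose a smooth function $g$ with $0\le g(B)\le B$ and $g'\le1$, such that $g(B)=B$ near $0$ and $g=0$ for $B\ge1/16$.

Let $\chi_1(S)$ be non-increasing, equal to $1$ for $S\le S_1$ and to $0$ for $S\ge S_1+1$. The number $S_1$ is chosen last, and it exceeds $1+\max_{B\le1/4}q$. Define
\[
h=v_0\big(B-\chi_1(S)g(B)\big)\;f\big(S-\chi_1(S)q\big).
\]
This function is smooth, and it equals $v_0(B)\max(S,0)$ outside a compact set. Where $h=0$ we have $h_S=0$. Where $h>0$ and $B>0$,
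\[
\partial_Bh=(1-\chi_1g')\,v_0'\,f-M\chi_1\,v_0\,f'<0 .
\]
So all forbidden points have $B=0$. There $h_S=N_1f'\cdot(1-\chi_1'q)$, and $h_S\le\kappa$ forces $f'<1$, hence $S<S_1$. It follows that the forbidden points lie over the critical points of $q_0$, in the layer $|S-q|<1$.

We convert each of these families into a gate. Near a critical point $c$ of $q_0$, choose coordinates $(t,y)$ on $X_0$ such that
\[
q=Mq_0(c)+t^2+Q(y),
\]
with $Q$ non-degenerate, and such that the positive $t$-axis is the marked ray. For large $M$, the region where these coordinates are defined and $g(B)=B$ contains any prescribed ball. Put $S_0=Mq_0(c)+2$ and $U=S-S_0-Q(y)$. In this region, for $S\le S_1$,
\[
h=N_1f(U+2-t^2).
\]
Choose a compactly supported smooth function $V(t)$ such that
\[
V(t)=-N_1f(2-t^2)\ \text{ for }t\ge\tfrac12,\qquad
V'(t)>2vt\ \text{ for }t\le\tfrac12\text{ and all }v\in[1,\kappa].
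\]
Such a $V$ exists. Indeed $V'(1/2)=N_1>\kappa$, and the inequality allows $V'$ to have any prescribed integral over $t<0$. Replace $h$ by
\[
h=N_1f(U+2-t^2)+V(t)\,\chi(U/R)\,\chi(|y|/R).
\]
Here $R$ is large, and $M$ and $S_1$ are chosen afterwards, so that the new term is supported in the region just described.

On the support of the new term, $|U|\ge R$ implies $f'\in\{0,1\}$. Then $h_S$ is within $O(1/R)$ of $0$ or $N_1$, and the point is not forbidden. At a forbidden point we therefore have $|U|<R$ and $h_S=N_1f'\in[1,\kappa]$. The equation
\[
0=\partial_yh=-h_S\nabla Q(y)+V(t)\,\nabla_y\big[\chi(|y|/R)\big]
\]
forces $y=0$. For $t\le1/2$ we get $h_t=V'(t)-2th_S>0$. For $t\ge1/2$,
\[
h_t=2tN_1\big(f'(2-t^2)-f'(U+2-t^2)\big).
\]
Since $0<f'(U+2-t^2)<1$, this vanishes only if $U=0$.

So the forbidden points lie on the arc $\{U=0,\ y=0,\ 1/2\le t\le2\}$. After a shift of $t$, this arc is a gate, with
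\[
G(U,t)=N_1\big(f(U+2-t^2)-f(2-t^2)\big),\qquad v(t)=N_1f'(2-t^2).
\]
Further along the marked ray $S_0-q\le-2$, so $h$ vanishes near height $S_0$. Hence the gate leads to a core along its arm. Proposition \ref{prop:transport} gives a function $h_0$ without forbidden points.

\subsection{The last level}

Let $K=kA+B$ and $s_*=K-k(1+\sigma\alpha(e_*))$, so that $\partial\Omega=\{s_*=0\}$. The action generated by $s_*$ is free where $z_n\ne0$ and has isotropy $\Z_k$ where $z_n=0$. Just inside $\partial\Omega$,
\[
H_2=\sigma(1+e_*)+v_*(B)\,s_*,\qquad v_*(B)=\frac1{k\,(1/N+B/\sigma)} .
\]
Put $\bar v=v_*(0)=N/k$. Then $0<v_*\le\bar v<1/2$ and $k\bar v>\kappa$.

The invariant map
\[
\pi(z)=[z_1:\dots:z_{n-1}:z_n^k]\in\CP^{n-1}
\]
has the property that $(s_*,\pi)$ is a submersion where $z_n\neq0$. Take a Morse function on $\CP^{n-1}$ with values in $[0,1]$. By a diffeomorphism, move its finitely many critical points into the hyperplane where the last coordinate vanishes. This is possible because $n\ge3$. Let $q_*$ be the pull-back of the resulting function by $\pi$. Then $dq_*$ and $ds_*$ are linearly independent wherever $z_n\ne0$.

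Let $\chi_2(S)$ be non-increasing, equal to $1$ for $S\le6$ and to $0$ for $S\ge7$. Define
\[
h_*=v_*(B)\,S+\big(\bar v-v_*(B)\big)f(S)+\kappa\,f\big(S-3-\chi_2(S)q_*\big).
\]
This equals $v_*(B)S$ for $S\le-1$, and $(\bar v+\kappa)S-3\kappa$ for $S\ge7$.

For small $\eps$, the Hamiltonian $\eps h_*(s_*/\eps,\cdot)$ has no forbidden relative equilibrium. On $z_n=0$ the velocity is $\partial_Sh_*\ge\bar v$, so the frequency exceeds $\kappa$. For $z_n\ne0$ there are three cases, according to the derivative $f'$ in the last term of $h_*$.
\begin{itemize}
\item If $f'=0$, then $0<\partial_Sh_*\le\bar v$, and the velocity has absolute value less than $1$.
\item If $0<f'<1$, then $2<S<5$ and $h_*=\bar vS+\kappa f(S-3-q_*)$. There is no relative equilibrium, because $dq_*$ and $ds_*$ are independent.
\item If $f'=1$, the velocity is at least $\bar v+\kappa$.
\end{itemize}

\paragraph{Proof of Theorem \ref{thm:main}.}
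Let $\eps$ be small compared with $\sigma$. We define $H$ in pieces.
\begin{itemize}
\item Near level $i$, over $X_i$, put $H=\sigma(1+e_i)+\eps h_i(s_i/\eps,x)$.
\item For $-\eps\le s_*\le7\eps$, put $H=\sigma(1+e_*)+\eps h_*(s_*/\eps,\cdot)$.
\item Elsewhere in $\Omega$, put $H=H_2$.
\end{itemize}
For small $\eps$ the modified regions are disjoint and avoid a neighbourhood of the origin.

At $s_*=7\eps$ the function $H$ agrees to infinite order with $(\bar v+\kappa)(K-k)+c$, where $c=O(\sigma)$ is a constant. Fix a smooth convex function $\Phi$ on $[k,\infty)$ which equals $(\bar v+\kappa)(K-k)$ on $[k,k+1]$ and equals $K^2$ for large $K$. It exists because the parabola $K^2$ lies strictly above that line. For $s_*\ge7\eps$ put
\[
H=\Phi(K)+c\,\chi(K-k).
\]
If $\sigma$ was taken small enough, this function of $K$ has derivative greater than $\kappa$. So all of its orbits have frequency greater than $\kappa$.

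The resulting $H$ is smooth. It equals $\sigma|z|^4$ near the origin and $K^2$ outside a compact set. It is positive away from the origin, since the modifications inside $\Omega$ have size $O(\eps)$ and occur where $H_2\ge\sigma$. This proves (i). Extend $\Phi$ by zero for $K\le k$. Then $H$ differs from the convex function $\Phi(K)$ by $O(\sigma)$, which proves the last assertion of the theorem.

For each $i$, choose a compact subset of $\R\times X_i$ which contains $\{S=0,\ B\le1/8\}$ and the support of the modification. For the last level take the range $-1\le S\le7$. By Lemma \ref{lem:slow}, a forbidden orbit of $H$ which meets one of the corresponding regions of $\C^n$ is a relative equilibrium. The three subsections above exclude this.

Any other orbit either lies in $\{s_*>7\eps\}$, or is an orbit of $H_2$ which avoids the sets $\{s_i=0,\ B\le1/8\}$. In the first case its frequency exceeds $\kappa$. In the second case it is not forbidden, by Lemma \ref{lem:skeleton}. This proves (ii). \qed

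\section{Some dynamical and variational consequences}

\paragraph{Proof of Corollary \ref{cor:order}.}
Apply Theorem \ref{thm:main} to the interval $[T/\ell,\ell T]$. A non-constant $T'$-periodic solution has minimal period at most $T'\le\ell T$. That minimal period is not in the interval, so it is less than $T/\ell$. \qed

\paragraph{Proof of Corollary \ref{cor:index}.}
Take $H$ from Corollary \ref{cor:order}, with $\ell>1/\delta$. A non-constant $T$-periodic solution $z$ is an $m$-fold iterate with $m>\ell$. The iteration inequality $|i_1(z;T)-m\,\hat\imath(z)|\le n$ (see \cite[Chapter 10]{Lon02}) gives the claim. \qed

\appendix

\section{Attaching a core to an orbit}\label{app}

We prove Lemma \ref{lem:arm}. The \emph{action} of a loop $\gamma$ in $\C^n$ is $\frac12\int\omega(\gamma,\dot\gamma)$, where $\omega$ is the standard symplectic form.

\paragraph{Step 1: loops of equal action.}
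We show that two embedded parametrized loops in $O$ with the same action are related by a Hamiltonian isotopy with compact support in $O$ (compare \cite{Gro86,Lau86}).

Since $O$ is simply connected and $2n\ge6$, the loops are joined by a smooth isotopy $\gamma_t$ of embedded loops. We take it to be stationary near $t=0$ and $t=1$. Let $\chi_\pm(\theta)$ be non-zero bump functions with disjoint supports. Over these supports, choose unit vectors $\xi_t(\theta)$ which are Hermitian orthogonal to $\dot\gamma_t(\theta)$. Add to $\gamma_t$ the spirals
\[
\Lambda^{-1/2}\big(c_+(t)\chi_+(\theta)e^{i\Lambda\theta}+c_-(t)\chi_-(\theta)e^{-i\Lambda\theta}\big)\,\xi_t(\theta).
\]
For bounded $c_\pm$ and large $\Lambda$ the displacement is small and normal, so the loops remain embedded in $O$.

The action changes by exactly $I_+c_+^2-I_-c_-^2$, where $I_\pm(t)=\frac12\int\chi_\pm^2+O(1/\Lambda)$. Let $d(t)$ be the change needed to keep the action constant. Choose $\rho(t)$ positive on the support of $d$ and zero near $t=0,1$, and set
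\[
2\sqrt{I_\pm}\,c_\pm=\rho\pm d/\rho,
\]
with $d/\rho=0$ outside the support of $d$. The corrected isotopy has constant action. So $\omega(\partial_t\gamma_t,\cdot)$ restricts to an exact form on $\gamma_t$. It is therefore the differential, along $\gamma_t$, of a function with compact support in $O$. These functions generate the required Hamiltonian isotopy, up to sign.

The same spirals show that $O$ contains an embedded loop of any prescribed action.

\paragraph{Step 2: placing the core.}
For a Hamiltonian circle action $\phi^\theta$ on a connected open subset of $\C^n$, the loop $\theta\mapsto D\phi^\theta(z)$ has a class in $\pi_1\Sp(2n)=\Z$, independent of $z$. For the linear action this class is $W=\sum_l m_l$.

Let $\mathcal A$ be the action of $\gamma$, and choose an embedded loop in $O$ of action $\mathcal A/k$. By the isotropic neighbourhood theorem \cite{Wei77}, it has a neighbourhood with symplectic coordinates $(\vartheta,\varsigma,w,u)$ as in Section \ref{sec:prelim}, in which the loop is $\{\varsigma=0,\ w=0,\ u=0\}$. Let $W_0$ be the class of the rotation in $\vartheta$, and put $j=W-kW_0$. Then $j$ is coprime to $k$, and the circle action of the core has class $kW_0+j=W$.

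Take a small pinwheel $\Pi$ in this core. It is isotropic, so its boundary orbit has $k$ times the action of the central loop, namely $\mathcal A$. By Step 1 we may move the core inside $O$ so that this boundary orbit is $\gamma$, with its parametrization. The class of the circle action is unchanged.

\paragraph{Step 3: matching the two actions.}
Both actions are free near $\gamma$. So each has local coordinates $(\theta,s,x)$, with $x\in\C^{n-1}$, in which $\gamma=\{s=0,\ x=0\}$ and the symplectic form is $ds\wedge d\theta+\omega(dx,dx)$. Choose these two charts so that $C$ and $\Pi$ lie over opposite halves of one real coordinate axis. Identifying the charts gives a symplectic germ $\Psi$ which fixes $\gamma$ pointwise and intertwines the two moment maps. The class of the loop $D\Psi|_\gamma$ is the difference of the classes of the two actions, which is zero.

Conjugate $\Psi$ by the dilations $(\theta,s,x)\mapsto(\theta,\tau^2s,\tau x)$ and let $\tau\to0$. This deforms $\Psi$, through symplectic germs fixing $\gamma$, to a map
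\[
(\theta,s,x)\longmapsto\big(\theta,\ s+\text{a quadratic form in }x,\ \Xi(\theta)x\big),
\]
which is determined by a loop $\Xi$ in $\Sp(2n-2)$. This loop has class zero, so contracting it continues the deformation to the identity.

The whole deformation fixes $\gamma$ pointwise, so it is Hamiltonian near $\gamma$. After a cut-off it extends to a Hamiltonian isotopy with compact support in $O$. Moving the core by this isotopy gives property (i).

\paragraph{Step 4: general position.}
Near $\gamma$, the pinwheel meets $C\cup E$ only in $\gamma$. Hamiltonian isotopies supported in $O$ and away from $\gamma$ can move any other point of $O$ in any direction. The sets $\Pi$ and $C\cup E$ have dimension at most two, and $2+2<2n$. By Sard's theorem, a small isotopy of this kind removes all the remaining intersections. This gives property (ii) and proves Lemma \ref{lem:arm}. \qed

\begin{thebibliography}{FKW99}

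\bibitem[AMY81]{AMY81} K.~T. Alligood, J.~Mallet-Paret, J.~A. Yorke, \emph{Families of periodic orbits: local continuability does not imply global continuability}, J. Differential Geom. 16 (1981), 483--492.

\bibitem[Bot56]{Bot56} R.~Bott, \emph{On the iteration of closed geodesics and the Sturm intersection theory}, Comm. Pure Appl. Math. 9 (1956), 171--206.

\bibitem[BHS18]{BHS18} L.~Buhovsky, V.~Humili\`ere, S.~Seyfaddini, \emph{A $C^0$ counterexample to the Arnold conjecture}, Invent. Math. 213 (2018), 759--809.

\bibitem[DL97]{DL97} D.~Dong, Y.~Long, \emph{The iteration formula of the Maslov-type index theory with applications to nonlinear Hamiltonian systems}, Trans. Amer. Math. Soc. 349 (1997), 2619--2661.

\bibitem[Eke90]{Eke90} I.~Ekeland, \emph{Convexity Methods in Hamiltonian Mechanics}, Springer, 1990.

\bibitem[EH85]{EH85} I.~Ekeland, H.~Hofer, \emph{Periodic solutions with prescribed minimal period for convex autonomous Hamiltonian systems}, Invent. Math. 81 (1985), 155--188.

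\bibitem[FKW99]{FKW99} G.~Fei, S.-K. Kim, T.~Wang, \emph{Minimal period estimates of periodic solutions for superquadratic Hamiltonian systems}, J. Math. Anal. Appl. 238 (1999), 216--233.

\bibitem[Gin95]{Gin95} V.~L. Ginzburg, \emph{An embedding $S^{2n-1}\to\R^{2n}$, $2n-1\ge7$, whose Hamiltonian flow has no periodic trajectories}, Internat. Math. Res. Notices 1995, no.~2, 83--98.

\bibitem[Gro86]{Gro86} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem[HPY17]{HPY17} X.~Hu, A.~Portaluri, R.~Yang, \emph{A dihedral Bott-type iteration formula and stability of symmetric periodic orbits}, arXiv:1705.09173.

\bibitem[Lau86]{Lau86} F.~Laudenbach, \emph{Homotopie r\'eguli\`ere inactive et engouffrement symplectique}, Ann. Inst. Fourier 36 (1986), 93--111.

\bibitem[Liu10]{Liu10} C.~Liu, \emph{Minimal period estimates for brake orbits of nonlinear symmetric Hamiltonian systems}, Discrete Contin. Dyn. Syst. 27 (2010), 337--355; arXiv:0908.0029.

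\bibitem[Lon94]{Lon94} Y.~Long, \emph{The minimal period problem of periodic solutions for autonomous superquadratic second order Hamiltonian systems}, J. Differential Equations 111 (1994), 147--174.

\bibitem[Lon02]{Lon02} Y.~Long, \emph{Index Theory for Symplectic Paths with Applications}, Birkh\"auser, 2002.

\bibitem[MY82]{MY82} J.~Mallet-Paret, J.~A. Yorke, \emph{Snakes: oriented families of periodic orbits, their sources, sinks, and continuation}, J. Differential Equations 43 (1982), 419--450.

\bibitem[Mos76]{Mos76} J.~Moser, \emph{Periodic orbits near an equilibrium and a theorem by Alan Weinstein}, Comm. Pure Appl. Math. 29 (1976), 727--747.

\bibitem[Rab78]{Rab78} P.~H. Rabinowitz, \emph{Periodic solutions of Hamiltonian systems}, Comm. Pure Appl. Math. 31 (1978), 157--184.

\bibitem[Wei73]{Wei73} A.~Weinstein, \emph{Normal modes for nonlinear Hamiltonian systems}, Invent. Math. 20 (1973), 47--57.

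\bibitem[Wei77]{Wei77} A.~Weinstein, \emph{Lectures on Symplectic Manifolds}, CBMS Regional Conference Series 29, Amer. Math. Soc., 1977.

\bibitem[Yor69]{Yor69} J.~A. Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. 22 (1969), 509--512.

\bibitem[Zha15]{Zha15} D.~Zhang, \emph{Minimal period problems for brake orbits of nonlinear autonomous reversible semipositive Hamiltonian systems}, Discrete Contin. Dyn. Syst. 35 (2015), 2227--2272; arXiv:1110.6915.

\bibitem[Zho25]{Zho25} Y.~Zhou, \emph{The Rabinowitz minimal periodic solution conjecture on partially convex reversible Hamiltonian systems and brake subharmonics}, arXiv:2509.25567.

\end{thebibliography}

\end{document}
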